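# Variance renormalisation at criticality – the functional renormalisation group of the generalised Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study variance renormalisation for an equation whose variance threshold coincides with its scaling threshold. The equation is the stationary generalised Anderson model with operator $(-\Delta)^{d/4}$, $d\le 4$, white noise, and a rotation-invariant nonlinearity such as $(\cos u,\sin u)$. We regularise it on a lattice with long-range couplings and multiply the noise by $\lambda|\log\varepsilon|^{-1/2}$. For every $\lambda>0$, the nonlinear term evaluated at the ground state converges in law to a new white noise. Its covariance solves Fisher's functional renormalisation group equation. At an explicit value of $\lambda$ this covariance develops a cusp and dimensional reduction fails. The convergence holds below, at and above that value.

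**Contents.** 1 Introduction · 2 The deterministic step · 3 The probabilistic step

## 1 Introduction

Regularity structures [Hai14, CH16] apply to a singular SPDE when the regularity of its noise exceeds two thresholds. One comes from scaling, and the other keeps the variances of the stochastic objects finite. For the generalised parabolic Anderson model (gPAM)
$$\partial_tu+(-\Delta)^{\alpha/2}u=g(u)\cdot\xi \tag{1.1}$$
with a spatial noise in dimension $d$, they are $-\alpha$ and $-\alpha/2-d/4$. If $d<2\alpha$, the variance threshold is met first. Hairer [Hai25] predicted that in such cases a multiplicative renormalisation produces a limit in law, driven by a new noise; see also [GT24, DaG26]. Gerencsér and Hsu [GH26] proved this for (1.1) with $d=\alpha=2$. There a single tree becomes the new white noise, and $g$ is replaced by $g'g$.

This paper concerns the case $d=2\alpha$, where both thresholds equal the regularity of white noise. Trees of every size now sit at the variance threshold, so no finite expansion can identify what replaces $g$.

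Weak coupling limits of critical equations are known for noises that are white in time [CSZ17, DG22, DGr23, CGT24], where one has Itô calculus or an explicit invariant measure. For spatial noise, the closest results concern the linear Anderson model in $d=4$. Gabriel and Rosati [GR26] identify its fluctuations perturbatively, and Deng and Shen [DS26] prove Gaussian fluctuations for the elliptic equation at small coupling. We know of no such result for a nonlinear $g$.

There is, however, a prediction. If $g(u+w)\cdot g(u)=\Gamma_0(w)$ does not depend on $u$, then (1.1) describes an elastic interface in a random medium. Fisher [Fis86] argued that the effective covariance then follows the flow
$$\partial_t\Gamma_t(w)=-\tfrac12\partial_w^2\big(\Gamma_t(0)-\Gamma_t(w)\big)^2. \tag{1.2}$$
While $\Gamma_t$ is smooth, $\Gamma_t(0)$ is constant, so the solution fluctuates as if the noise were additive. This is called dimensional reduction. The flow creates a cusp at $w=0$ in finite time, after which $\Gamma_t(0)$ decreases. Rigorous bounds on the height of such interfaces are available [DEHP24], but to our knowledge (1.2) has not been derived from a microscopic model. We derive it on both sides of the cusp.

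Throughout, $d\in\{1,2,3,4\}$, $\alpha=d/2$ and $c_d=|S^{d-1}|/(2\pi)^d$.

**Assumption 1.1.**

(a) One has $g(u)=(a_j\cos ju,\,a_j\sin ju)_{j=1}^m\ne0$, and $\Gamma_0(w)=\sum_ja_j^2\cos jw$ satisfies $\Gamma_0'''\ge0$ on $[0,\pi]$.

(b) The function $J$ on $\mathbf Z^d\setminus\{0\}$ is even and summable, and for some $c,C>0$,
$$\omega(p):=\sum_zJ(z)(1-\cos p\cdot z)\sim|p|^\alpha\ \text{ as }p\to0,\qquad J(z)\ge c|z|^{-d-\alpha}\log^{-C}(1+|z|).$$

The basic example for (a) is $g=(\cos,\sin)$. For (b) one can take a multiple of $|z|^{-d-\alpha}$ if $d\le3$. If $d=4$, one can add an arbitrarily small multiple of $|z|^{-6}\log^{-2}(1+|z|)$ to the nearest-neighbour kernel and normalise.

For $1/\varepsilon\in\mathbf N$, the operator $\mathcal L_\varepsilon u(x)=\varepsilon^{-\alpha}\sum_zJ(z)(u(x)-u(x+\varepsilon z))$ on $\mathbf T^d_\varepsilon=\varepsilon\mathbf Z^d/\mathbf Z^d$ discretises $(-\Delta)^{d/4}$. Let $\xi_\varepsilon(x)$ be independent centred Gaussian vectors in $\mathbf R^{2m}$ with covariance $\varepsilon^{-d}\mathrm{Id}$. For $w\in\mathbf R$ consider
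$$(1+\mathcal L_\varepsilon)(u-w)=\delta\,g(u)\cdot\xi_\varepsilon,\qquad\delta=\lambda|\log\varepsilon|^{-1/2}. \tag{1.3}$$
This equation may have many solutions. Let $W$ be the mean-zero antiderivative of $g$. We denote by $u^w_\varepsilon$ the *ground state*, the almost surely unique minimiser of
$$\sum_x\Big(\tfrac12(u-w)(1+\mathcal L_\varepsilon)(u-w)-\delta\,W(u)\cdot\xi_\varepsilon\Big)(x).$$
A function $h$ on $\mathbf T^d_\varepsilon$ is identified with the distribution $\varepsilon^d\sum_xh(x)\delta_x$.

We call a continuous distributional solution of (1.2) *admissible* if it starts from $\Gamma_0$, is even and $2\pi$-periodic, and $-\Gamma_t'$ is concave on $(0,\pi)$ with $0<-\Gamma'_t(w)\le C(\pi-w)$ there.

**Theorem 1.2.** *Under Assumption 1.1, equation (1.2) has a unique admissible solution $(\Gamma_t)_{t\ge0}$. Let $\lambda>0$ be arbitrary, set $T=c_d\lambda^2$, and let $(\eta_w)_{w\in\mathbf R}$ be centred jointly Gaussian distributions on $\mathbf T^d$ with*
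$$\mathbb E\,\eta_w(\varphi)\eta_{w'}(\psi)=\Gamma_T(w-w')\int\varphi\psi .$$
*Then the following hold as $\varepsilon\to0$.*

*(i) In law in $H^{-a}(\mathbf T^d)$ for any $a>d/2$, jointly for finitely many $w$,*
$$g(u^w_\varepsilon)\cdot\xi_\varepsilon\to\eta_w,\qquad\delta^{-1}(u^w_\varepsilon-w)\to\big(1+(-\Delta)^{d/4}\big)^{-1}\eta_w .$$

*(ii) The value $u^w_\varepsilon(0)$ converges in law to a Gaussian with mean $w$ and variance $\Sigma_T=\int_0^T\Gamma_t(0)\,dt$.*

**Theorem 1.3.** *Let $t_c=1/(3|\Gamma_0''(0)|)$.*

*(i) For $t<t_c$ one has $\Gamma_t\in C^{1,1}$ and $\Gamma_t(0)=\Gamma_0(0)$.*

*(ii) For $t>t_c$ one has $\Gamma_t'(0+)<0$ and $\Gamma_t(0)=\Gamma_0(0)-\int_{t_c}^t\Gamma_r'(0+)^2\,dr<\Gamma_0(0)$.*

*(iii) As $t\to\infty$, $\;t\,\Gamma_t(w)=\frac{\pi^2}9-\frac{w(2\pi-w)}6+O(1/t)$ uniformly on $[0,2\pi]$.*

For $g=(\cos,\sin)$ and $d=4$ the transition is at $\lambda^2=8\pi^2/3$. By (iii), $\Sigma_T=\frac{\pi^2}9\log T+O(1)$ for every $g$ in our class. The limit in (iii) is the Bragg glass fixed point predicted in [GL95, CGL99].

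**Remark 1.4.** The proof of Lemma 3.8 also gives joint convergence with $\xi_\varepsilon$. One has $\eta_w=\bar g(w)\cdot\xi+\eta_w^\perp$, where $\bar g=e^{\frac12\Sigma_T\partial_w^2}g$ and $\eta^\perp$ is independent of $\xi$. By (2.5), infinitely many Fourier coefficients of $\Gamma_T$ are positive. Thus infinitely many independent white noises are created, compared with one in [GH26].

**Remark 1.5.** We treat neither the parabolic dynamics nor the linear case $g(u)=u$. The lower bound on $J$ excludes the pure nearest-neighbour discretisation in $d=4$. It is essential only in Proposition 3.3. The condition on $\Gamma_0'''$ is used only in Section 2. Without it, (i) and (ii) of Theorem 1.2 hold along subsequences, for some continuous solution of (1.2).

Several ingredients come from earlier work. Le Doussal defined the effective covariance through ground states in a parabolic well [LD06a], and wrote down its formal flow for two correlated noises [LD06b]. The shift symmetry of Section 3.1 is the statistical tilt symmetry of [SVBO88], which is also central in [DEHP24]. The interpolation formula (3.5) is the one used in [Cha14]. Viewing a point value as a diffusion indexed by the scale follows [DG22, DGr23].

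Section 2 analyses (1.2) and reduces both theorems to a probabilistic statement, Theorem 2.5. Section 3 proves that statement, without any expansion in trees.

## 2 The deterministic step

Before the cusp, (1.2) is a porous medium equation, and $t_c$ is a waiting time in the sense of [ACK83]. Afterwards the equation is nonlocal, and uniqueness needs an argument. Primes denote derivatives in $w$.

### 2.1 Admissible solutions

Let $\Gamma$ be admissible on $[0,T]$, and set
$$Y_t=\Gamma_t(0)-\Gamma_t,\qquad Z=Y',\qquad\gamma_t=Z_t(0+),\qquad b_t=Z_t'(0+).$$
The function $\Gamma$ is Lipschitz in $w$ and solves $\partial_t\Gamma=(Y\Gamma')'$. Mollifying in $w$ shows that it is $\frac12$-Hölder in $t$. Since $Y>0$ on $(0,2\pi)$, interior Schauder theory [LSU68] shows that it is a classical solution there, smooth in $w$. Concavity gives $-C\le Z'\le b$ and $b\in[-\gamma/\pi,\infty]$.

**Lemma 2.1.** *One has $\Gamma_t(0)=\Gamma_0(0)-\int_0^t\gamma^2$. If $\gamma_r>0$, then for $r\le t\le T$,*
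$$\frac1{\gamma_t}\le\frac1{\gamma_r}+\frac3\pi(t-r),\qquad\exp\int_r^tb^+\lesssim\gamma_r^{-1/3}. \tag{2.1}$$

*Proof.* We have $\partial_t\Gamma=-(YZ'+Z^2)$. Since $Y\lesssim w$ and $-Cw\le wZ'\le Z-\gamma$, the term $YZ'$ tends to $0$ boundedly as $w\downarrow0$. This gives the first claim, and hence
$$\partial_tY=YZ'+Z^2-\gamma^2. \tag{2.2}$$
Divide by $w$. The right-hand side becomes $\frac YwZ'+(Z+\gamma)\frac{Z-\gamma}w$. It is bounded below, and its lower limit as $w\downarrow0$ is at least $3\gamma b$, where $0\cdot\infty=0$. By Fatou's lemma, for all $r\le t$,
$$\gamma_t-\gamma_r\ge3\int_r^t\gamma b\ge-\frac3\pi\int_r^t\gamma^2 .$$
Comparison with $\dot y=-\frac3\pi y^2$ gives the first bound in (2.1). On $[r,T]$, the function $\log\gamma$ is therefore the sum of a nondecreasing and a Lipschitz function, and its derivative is at least $3b$ almost everywhere. As $\gamma$ is bounded above and $b$ below, the second bound follows. ∎

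**Proposition 2.2.** *There is at most one admissible solution on $[0,T]$.*

*Proof.* Take two solutions, indexed by $1$ and $2$, and set $y=Y_2-Y_1$ and $\nu=\gamma_1^2-\gamma_2^2$. On $(0,2\pi)$,
$$\partial_ty=\tfrac12(Y_2^2-Y_1^2)''+\nu=Y_2y''+(Z_1+Z_2)y'+Z_1'y+\nu. \tag{2.3}$$
The fluxes $Y_iZ_i$ vanish at the endpoints, so Kato's inequality gives $\|y_t\|_{L^1}\le2\pi\int_0^t|\nu|$. Thus $y=0$ up to the time $t_*=\inf\{t:\gamma_1+\gamma_2>0\}\wedge T$.

Let $r>t_*$, and label the solutions so that $\bar\gamma:=\gamma_1(r)\ge\gamma_2(r)$. By (2.1), $\bar\gamma>0$ and $\gamma_i\lesssim\bar\gamma$ on $[t_*,r]$. Since $y$ is Lipschitz in $w$,
$$\|y_r\|_\infty\lesssim\|y_r\|_{L^1}^{1/2}\lesssim\bar\gamma\,(r-t_*)^{1/2}.$$

Let $M_\pm=\max_w(\pm y)\ge0$. Where $M_\pm>0$, the maximum is attained in $(0,2\pi)$. There $M_\pm$ is locally Lipschitz, and (2.3) gives $\dot M_\pm\le b_1^+M_\pm\pm\nu$. Where $M_\pm=0$, comparing the slopes at $0$ gives $\pm\nu\ge0$. Consequently
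$$M_\pm(t)\le M_\pm(r)+\int_r^t(b_1^+M_\pm\pm\nu).$$
When these two inequalities are added, $\nu$ cancels. Gronwall's lemma and (2.1) then give $\|y_t\|_\infty\lesssim\bar\gamma^{2/3}(r-t_*)^{1/2}$ for $t\ge r$. Let $r\downarrow t_*$. ∎

### 2.2 Graded flows

The probabilistic step produces the following object, in which $s$ will be the correlation between two copies of the noise.

**Definition 2.3.** A *graded flow* on $[0,T]$ is a family $(\Gamma^s)_{s\in(0,1]}$ of continuous functions of $(t,w)$, even and $2\pi$-periodic in $w$, with the following properties. Their Fourier coefficients are nonnegative and nondecreasing in $s$, and $\Gamma^s\to\Gamma^1$ uniformly as $s\to1$. For $s<1$, all $w$-derivatives of $\Gamma^s$ are continuous, and
$$\partial_t\Gamma^s=-\tfrac12\partial_w^2(\sigma_t-\Gamma^s)^2,\qquad\Gamma^s_0=s\Gamma_0,\qquad\sigma_t:=\Gamma^1_t(0). \tag{2.4}$$

**Lemma 2.4.** *For a graded flow, $\Gamma^1$ is admissible and satisfies $Z_t(w)\le\frac{\pi-w}{3(t+t_c)}$ on $(0,\pi)$. For $t<t_c$ it belongs to $C^{1,1}$.*

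*Proof.* Letting $s\to1$ in (2.4) gives (1.2). For $s<1$ put $a=\sigma-\Gamma^s\ge0$ and $Z=a'$. Then
$$\partial_tZ'=a(Z')''+4Z(Z')'+3(Z')^2,\qquad\partial_tZ''=a(Z'')''+5Z(Z'')'+10Z'Z''.$$
Both $Z$ and $Z''$ vanish at $0$ and $\pi$. By the maximum principle, $Z''\le0$ on $[0,\pi]$, and so $Z\ge0$ there. Initially $|Z'|\le1/(3t_c)$. Comparison with $\dot y=3y^2$ gives $Z'\ge-\frac1{3(t+t_c)}$ for all $t$, and $Z'\le\frac1{3(t_c-t)}$ for $t<t_c$. Concavity and the claimed bounds pass to the limit $s\to1$.

For $k\ne0$, the Fourier coefficients of $\Gamma^1$ satisfy
$$\partial_t\hat\Gamma(k)=k^2\big(\tfrac12(\hat\Gamma*\hat\Gamma)(k)-\sigma\hat\Gamma(k)\big)\ge-k^2\sigma\hat\Gamma(k). \tag{2.5}$$
Hence $\Gamma^1_t$ is never constant. By concavity, $Z>0$ on $(0,\pi)$. ∎

### 2.3 Proof of Theorems 1.2 and 1.3

**Theorem 2.5.** *Let $\lambda>0$ and $T=c_d\lambda^2$. For every sequence $\varepsilon\to0$ there are a subsequence and a graded flow on $[0,T]$ such that (i) and (ii) of Theorem 1.2 hold along the subsequence with $\Gamma=\Gamma^1$.*

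*Proof of Theorem 1.2.* Theorem 2.5 and Lemma 2.4 give an admissible solution on every $[0,T]$. It is unique by Proposition 2.2, so all subsequential limits agree. ∎

*Proof of Theorem 1.3.* Part (i) follows from Lemmas 2.4 and 2.1.

For (ii), suppose that $\gamma_{t_1}=0$ for some $t_1>t_c$. By (2.1), $\gamma=0$ on $[0,t_1]$. Set $p_w=Y(w)/w^2$. From $Z'\ge-C$ we get $Z/w\ge p_w-C$, so (2.2) gives
$$\dot p_w=p_wZ'+(Z/w)^2\ge(p_w-C)_+^2-Cp_w .$$
Since $p_w$ stays finite up to time $t_1$, it is bounded on $[0,t_c]$ uniformly in $w$. As $w\downarrow0$ we have $p_w\to b/2$. Thus $b$ is bounded on $[0,t_c]$, and Fatou's lemma gives $b_t\ge\frac1{3t_c}+3\int_0^tb^2$. This forces $b_t\ge\frac1{3(t_c-t)}$, a contradiction. The formula for $\Gamma_t(0)$ comes from Lemma 2.1.

For (iii), combine (ii), (2.1), concavity and Lemma 2.4. For large $t$ they give
$$\frac{\pi-w}{3t+C}\le\gamma_t\Big(1-\frac w\pi\Big)\le Z_t(w)\le\frac{\pi-w}{3t}.$$
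It remains to integrate in $w$ and use $\int_0^{2\pi}\Gamma_t=0$. ∎

## 3 The probabilistic step

We introduce a mass that cuts off the scales above a length $\ell$, and follow the ground state energy as $\ell$ grows. The proof of Theorem 2.5 has four parts.

1. Convexity of the energy in the noise gives a sharp a priori bound at every coupling (Section 3.1).
2. Scales above $\ell$ act on the smaller ones through one real number, which is independent of the local noise (Section 3.2).
3. This yields an approximate version of (2.4), with an unidentified coefficient $\sigma_t$ (Section 3.3).
4. To show that $\sigma_t=\Gamma^1_t(0)$, we prove that no variance escapes to Wiener chaoses of very high order (Section 3.4). This is the step that determines the flow after the cusp.

### 3.1 The framework

We use lattice units. Let $L=1/\varepsilon=e^{\lambda^2/\delta^2}$ and $\Lambda=\mathbf Z^d/L\mathbf Z^d$, let $\mathcal Lu(x)=\sum_zJ(z)(u(x)-u(x+z))$, and let $(\xi_x)_{x\in\Lambda}$ be independent standard Gaussian vectors. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ refer to counting measure on $\Lambda$, while $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\mathbb P)$. The operator $\mathbb E_S$ integrates out $\xi_S=(\xi_x)_{x\in S}$. Fix
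$$\tau=\delta^{1/2},\quad M=\frac{\tau}{c_d\delta^2},\quad\kappa=\delta^{9/10},\quad K=\delta^{-1/1000},\quad s_*=1-K^{-6},\quad D=e^{\log^2\delta}.$$

We write $a\preceq b$ if $a\lesssim b|\log\delta|^C$ for some $C$. A number is *negligible* if it is $O(\delta^n)$ for all $n$. Thus $D^{-c}$ is negligible for $c>0$, while $\log D\preceq1$. A random variable is negligible if its $L^1$ norm is. All variables to which we apply this word have moments bounded by powers of $1/\delta$, so their $L^p$ norms are then negligible too.

**Linear estimates.** For $1\le\ell\le L$ let $A_\ell=\ell^{-\alpha}+\mathcal L$. Since $\omega(p)\asymp|p|^\alpha$ on $[-\pi,\pi]^d$ and $d=2\alpha$, the kernel of $e^{-aA_\ell}$ is bounded by $Ca^{-2}$. It is nonnegative and has mass at most $1$. Averaging $\omega$ over $|p|\le1/r$ gives $\sum_zJ(z)(1\wedge|z|^2r^{-2})\lesssim r^{-\alpha}$.

A *bump at scale* $r\le L$ is the periodisation of $\Psi((\cdot-y)/r)$, where $\Psi$ is a fixed smooth function supported in the unit ball. Constants may depend on $\Psi$. Such a bump $\psi$ satisfies
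$$\|\mathcal L\psi\|_\infty\lesssim r^{-\alpha},\qquad\|\mathcal L\psi\|_1\lesssim r^\alpha,\qquad\big\|A_\ell^{-1}|A_\ell\psi|\big\|_\infty\lesssim1\ \text{ if }r\le\ell. \tag{3.1}$$
For the last bound, split $A_\ell^{-1}=\int_0^\infty e^{-aA_\ell}da$ at $a=r^\alpha$.

We divide the dual torus into *shells*: the ball $\{|p|\le1/\ell\}$ and the dyadic annuli around it. A shell of outer radius $1/r$ has $O((L/r)^d)$ points, and $(\ell^{-\alpha}+\omega)^{-2}\lesssim r^d$ on it. Its contribution to $\|A_\ell^{-1}\varphi\|_2^2$ is therefore at most a constant times the maximum of $|\hat\varphi|^2$ over the shell.

**The energy.** Set
$$H_\ell(u)=\tfrac12\langle u,A_\ell u\rangle-\delta\sum_xW(u(x))\cdot\xi_x,\qquad V_\ell=-\delta^{-1}\min H_\ell .$$
Then $V_\ell$ is a convex Lipschitz function of $\xi$. There is an antisymmetric matrix $\Omega$ with $g=W'=\Omega W$. At a point of differentiability of $V_\ell$, every minimiser $v_\ell$ satisfies
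$$\nabla_xV_\ell=W(v_\ell(x)),\qquad A_\ell v_\ell=\delta f_\ell,\qquad f_\ell(x):=g(v_\ell(x))\cdot\xi_x=\Omega\nabla_xV_\ell\cdot\xi_x,$$
where $\nabla_x$ is the gradient in $\xi_x$. In particular, the minimiser is almost surely unique.

**Lemma 3.1.** *For every $\psi:\Lambda\to\mathbf R$ one has $\mathbb E e^{\langle f_\ell,\psi\rangle}\le\exp\big(\frac12\Gamma_0(0)\|\psi\|_2^2\big)$.*

*Proof.* The matrix $\mathsf K=\bigoplus_x\psi(x)\Omega$ is antisymmetric. We have $\langle f_\ell,\psi\rangle=\xi\cdot\mathsf K\nabla V_\ell$ and $|\mathsf K\nabla V_\ell|^2=\Gamma_0(0)\|\psi\|_2^2$. Let $V$ be a mollification of $V_\ell$, with Hessian $\mathsf H\ge0$. The map $\xi\mapsto\xi-\mathsf K\nabla V(\xi)$ has Jacobian
$$\det(1-\mathsf K\mathsf H)=\det(1-\mathsf H^{1/2}\mathsf K\mathsf H^{1/2})\ge1,$$
because $\mathsf H^{1/2}\mathsf K\mathsf H^{1/2}$ is antisymmetric. The map is also proper, so it is a diffeomorphism. Changing variables in the Gaussian integral gives
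$$1\ge\mathbb E\exp\big(\xi\cdot\mathsf K\nabla V-\tfrac12|\mathsf K\nabla V|^2\big).$$
By Jensen's inequality, $|\mathsf K\nabla V|^2\le\Gamma_0(0)\|\psi\|_2^2$. Fatou's lemma removes the mollification. ∎

Say that $X$ has *size* $b$ if $\mathbb Ee^{tX}\le e^{Cb^2t^2}$ for all $t\in\mathbf R$. Such a variable is centred. By Lemma 3.1, $\langle v_\ell,\varphi\rangle$ has size $\delta\|A_\ell^{-1}\varphi\|_2$. In particular, $v_\ell(x)$ has size $\delta(1+\log\ell)^{1/2}\lesssim1$. Truncating at $b|\log\delta|$ shows that, for $h\ge\delta^2$ and $\delta\le b\lesssim1$,
$$X\text{ has size }b\ \text{ and }\ \mathbb E|X|\lesssim h\quad\Longrightarrow\quad\mathbb EX^2\preceq hb. \tag{3.2}$$

**Shifts and ordering.** For $\psi:\Lambda\to\mathbf R$, the rotation $\xi_x\mapsto e^{-\psi(x)\Omega}\xi_x$ preserves the law of $\xi$ and turns $W(u)\cdot\xi_x$ into $W(u+\psi(x))\cdot\xi_x$. Let $U_\psi$ denote composition with this rotation. Then
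$$u_\ell[\psi]:=\psi+U_\psi v_\ell$$
minimises $H_\ell(u)-\langle A_\ell\psi,u\rangle$. Real numbers are regarded as constant functions, so $u^w_\varepsilon(\varepsilon x)=u_L[w](x)$. A direct computation gives
$$H_\ell(u)+H_\ell(v)-H_\ell(u\vee v)-H_\ell(u\wedge v)=\sum_{x,z}J(z)\,(v-u)_+(x)\,(v-u)_-(x+z). \tag{3.3}$$

**Lemma 3.2.**

*(a) If $A_\ell\varphi\le A_\ell\psi$, then $u_\ell[\varphi]\le u_\ell[\psi]$. In general, $\mathbb E|u_\ell[\psi]-u_\ell[\varphi]|\le A_\ell^{-1}|A_\ell(\psi-\varphi)|$ pointwise.*

*(b) If $\varphi\ge\mathbf 1_S$ and $A_\ell\varphi\ge0$, then $\mathbb E|v_\ell-\mathbb E_Sv_\ell|\le2\delta^{-2}\varphi$ pointwise, up to a negligible error.*

*(c) Let $\tilde v_\ell(x)=\mathbb E[v_\ell(x)\mid\xi_{B(x,D\ell)}]$. Then $v_\ell(x)-\tilde v_\ell(x)$ is negligible.*

*Proof.* Let $H$ and $H'$ differ from $H_\ell$ by sums of single-site terms, and write $H'(u)-H(u)=\sum_xh_x(u(x))$. Suppose they have unique minimisers $u,u'$, and that at each $x$ either $h_x$ is nonincreasing or $u(x)\le u'(x)$. By (3.3),
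$$H(u\wedge u')+H'(u\vee u')\le H(u)+H'(u'),$$
and so $u\le u'$. This proves the first claim in (a).

For the second, let $\varphi^\pm$ be defined by $A_\ell\varphi^+=A_\ell\varphi\vee A_\ell\psi$ and $A_\ell\varphi^-=A_\ell\varphi\wedge A_\ell\psi$. Both configurations lie between $u_\ell[\varphi^-]$ and $u_\ell[\varphi^+]$, whose difference has mean $\varphi^+-\varphi^-$.

For (b), let $v'$ be the minimiser after resampling $\xi_S$, and let $u^\pm=u_\ell[\pm\delta^{-2}\varphi]$. The probability that $\|v_\ell\|_\infty\ge\delta^{-2}/2$ is at most $2L^de^{-c\delta^{-4}}$, which is negligible. Outside an event of negligible probability we thus have $u^-\le v'\le u^+$ on $S$, and hence everywhere by the comparison above. Also $u^-\le v_\ell\le u^+$, and $\mathbb E(u^+-u^-)=2\delta^{-2}\varphi$.

Part (c) is trivial if $D\ell\ge L$. Otherwise take a bump $0\le\chi\le1$ at scale $D\ell/2$, centred at $x$, with $\chi(x)=1$. By (3.1), part (b) applies to $\varphi=1-\chi+CD^{-\alpha}$ and $S=B(x,D\ell)^c$. ∎

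For $\theta\in\mathbf R$ put $\tilde u_\ell[\theta]=\theta+U_\theta\tilde v_\ell$. At each site this is a conditional expectation of $u_\ell[\theta]$, so it is nondecreasing in $\theta$ and has mean $\theta$.

**Charges.** Write $U_\psi=e^{iq_\psi}$ with $q_\psi=\sum_x\psi(x)q_x$. Let $\mathcal N_x$ be the Ornstein–Uhlenbeck number operator in $\xi_x$, and put $\mathcal N_S=\sum_{x\in S}\mathcal N_x$, $\mathcal N=\mathcal N_\Lambda$ and $q=\sum_xq_x$. All these operators are diagonal in the basis of products of complex Hermite polynomials. The *charges* $q_x$ have integer spectrum, and
$$|q_x|\le m\mathcal N_x,\qquad\langle f_\ell,\psi\rangle=iq_\psi V_\ell. \tag{3.4}$$
The operator $s^{\mathcal N_S}$ is Markov. By Mehler's formula, $(X',s^{\mathcal N}X)=\mathbb E X'X^s$, where $X^s$ is $X$ evaluated at $s\xi+\sqrt{1-s^2}\,\xi'$ and $\xi'$ is an independent copy of $\xi$. We also have
$$\partial_s(X',s^{\mathcal N_S}X)=\sum_{x\in S}(\nabla_xX',s^{\mathcal N_S}\nabla_xX),\qquad(X,\mathcal N_SX)=\sum_{x\in S}\|\nabla_xX\|^2. \tag{3.5}$$
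See [Jan97] for these facts. In particular, $(V_\ell,\mathcal N_SV_\ell)\lesssim|S|$.

The *support* of a basis vector is $\{x:\mathcal N_x>0\}$, and $\operatorname{diam}$ denotes its diameter. A support that contains $x$ and has diameter above $2D\ell$ is not contained in $B(x,D\ell)$. Hence (3.5) and Lemma 3.2(c) show that
$$L^{-d}(V_\ell,\mathcal N\mathbf 1_{\operatorname{diam}>2D\ell}V_\ell)\quad\text{is negligible.} \tag{3.6}$$

### 3.2 Separation of scales

For $\ell\le\ell'$ define the coarse field
$$\phi_{\ell,\ell'}=e^{-D^{20}\ell^\alpha A_{\ell'}}v_{\ell'}.$$
Counting shells shows that its values have size $\delta(1+\log(\ell'/\ell))^{1/2}$. Let $\mathcal G=\delta^2\mathbf Z\cap[-1/\delta,1/\delta]$. This set has $O(\delta^{-3})$ elements, so errors that are uniformly negligible for fixed $\theta\in\mathcal G$ remain negligible for random $\theta\in\mathcal G$.

**Proposition 3.3.** *Let $D\le\ell\le\ell'\le L$ with $D^4\ell\le L$, let $y\in\Lambda$, and put $S=B(y,D^3\ell)$. There is a $\mathcal G$-valued function $\Theta$ of $\xi_{S^c}$ with $\|\Theta-\phi_{\ell,\ell'}(y)\|\lesssim\delta^2$ and the following property. For $x\in B(y,D^2\ell)$, up to a negligible error,*
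$$\big|v_{\ell'}(x)-\tilde u_\ell[\Theta](x)\big|\le I_x[\Theta],\qquad I_x[\theta]:=\tilde u_\ell[\theta+\kappa](x)-\tilde u_\ell[\theta-\kappa](x). \tag{3.7}$$
*In particular, the left-hand side has expectation $O(\kappa)$.*

*Proof.* Write $v=v_{\ell'}$, $A=A_{\ell'}$, $a=D^{20}\ell^\alpha$ and $\phi=\phi_{\ell,\ell'}(y)$. Take a bump $\chi\ge\mathbf 1_S$ at scale $2D^3\ell$, and put $\varphi=A^{-1}|A\chi|\ge\chi$. Since $\|A\chi\|_1\lesssim D^{12}\ell^\alpha$,
$$e^{-aA}\varphi=\int_a^\infty e^{-a'A}|A\chi|\,da'\lesssim D^{-8}.$$
By Lemma 3.2(b), $\phi-\mathbb E_S\phi$ is negligible. Let $\Theta$ be a point of $\mathcal G$ nearest to $\mathbb E_S\phi$. Then $|\Theta-\phi|\le\delta^2$ outside an event of negligible probability.

Let a bar denote the average over $B(x,\ell/D)$. We claim that $\bar v-\phi$ and $\bar v_\ell$ have size $\delta(\log D)^{1/2}$. By Parseval's identity, frequencies above $D/\ell$ contribute $O(1)$ to the relevant squared norms. There are $O(\log D)$ shells between $(D^{40}\ell)^{-1}$ and $D/\ell$. On a shell of radius $1/r$ with $D^{40}\ell\le r\le\ell'$, the test function defining $\bar v-\phi$ has Fourier transform $O(D^3\ell/r+ar^{-\alpha})$, and these terms are summable. This proves the claim. Consequently, outside an event of negligible probability,
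$$\bar u_\ell[\Theta-\kappa]+\kappa/2\le\bar v\le\bar u_\ell[\Theta+\kappa]-\kappa/2. \tag{3.8}$$

Now fix $|\theta|\le2/\delta$ and let $u=u_\ell[\theta]$. Comparing $u$ with $v$ in the functional minimised by $u$ gives
$$H_{\ell'}(u)-H_{\ell'}(v)\le\ell^{-\alpha}\big(\|v-\theta\|_2^2+\|u\|_2^2\big).$$
Since $v$ minimises $H_{\ell'}$, this also bounds the left-hand side of (3.3) for $H_{\ell'}$. By stationarity,
$$\sum_zJ(z)\,\mathbb E\big[(v-u)_\pm(x)\,(v-u)_\mp(x+z)\big]\lesssim\delta^{-2}\ell^{-\alpha}.$$
For $0<|z|\le\ell/D$ we have $J(z)\gtrsim\delta^C(\ell/D)^{-d-\alpha}$. Therefore
$$\mathbb E\big[(v-u)_\pm(x)\,\overline{(v-u)_\mp}\,\big]\lesssim\delta^{-C}D^{-\alpha},$$
which is negligible. Apply this for all $\theta\in\mathcal G\pm\kappa$. On the event (3.8), the second factor is at least $\kappa/2$ when $\theta=\Theta\pm\kappa$. Hence $v(x)$ lies between $u_\ell[\Theta-\kappa](x)$ and $u_\ell[\Theta+\kappa](x)$, up to a negligible error.

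Monotonicity and Lemma 3.2(c) now give (3.7). Finally, $I_x[\cdot]$ is independent of $\Theta$, so $\mathbb EI_x[\Theta]=2\kappa$. ∎

### 3.3 The approximate flow

For $s\in[0,1]$ define
$$R^s_\ell(w)=L^{-d}\operatorname{Cov}(U_wV_\ell,V_\ell^s)=\sum_{k\in\mathbf Z}\hat R^s_\ell(k)e^{ikw},\qquad\Gamma^s_\ell=-(R^s_\ell)'',\qquad Q^s_\ell=\partial_sR^s_\ell.$$
The coefficients $\hat R^s_\ell(k)=L^{-d}(V_\ell,s^{\mathcal N}\mathbf 1_{\mathcal N\ge1}\mathbf 1_{q=k}V_\ell)$ are nonnegative, even in $k$ and nondecreasing in $s$. By Lemma 3.1 and (3.4),
$$\sum_kk^2\hat R^1_\ell(k)\le\Gamma_0(0),\qquad\|\partial_w^jR^s_\ell\|_\infty+\|\partial^j_wQ^s_\ell\|_\infty\lesssim_j(1-s)^{-j}. \tag{3.9}$$
Let $R_*(w)=W(u+w)\cdot W(u)$, so that $-R_*''=\Gamma_0$. Formula (3.5) gives the exact identity
$$Q^s_\ell(w)=\mathbb E\,R_*\big(u_\ell[w](0)-v^s_\ell(0)\big). \tag{3.10}$$
The effective covariance is thus determined by one-point laws. In particular, a Taylor expansion shows that
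$$R^s_\ell=sR_*+O(\tau)\qquad\text{for }\ell\le e^{2M}. \tag{3.11}$$

A *step* is a pair $\ell\ge e^M$, $\ell'=e^M\ell\le L$. For a step, write $\phi=\phi_{\ell,\ell'}(0)=\delta\langle f_{\ell'},\varphi\rangle$, where $\varphi$ is the kernel of $A_{\ell'}^{-1}e^{-D^{20}\ell^\alpha A_{\ell'}}$. Set
$$\varsigma_\ell=\mathbb E\phi^2,\qquad\tau_\ell=\delta^2\|\varphi\|_2^2 .$$
For $D/\ell'\le|p|\le1/(D^{50}\ell)$ we have $|\hat\varphi(p)|^2=(1+o(1))|p|^{-d}$. The other frequencies contribute $O(\log D)$ to $\|\varphi\|_2^2$. Hence, uniformly over steps, $\tau_\ell=(1+o(1))\tau$ and $\varsigma_\ell\lesssim\tau$.

**Lemma 3.4.** *For every step, $s<1$ and $n=(1-s)^{-1}$, uniformly in $w$,*
$$L^{-d}\big(V_{\ell'}-V_\ell,\ \mathcal N(V_{\ell'}-V_\ell)\big)\lesssim\tau^{1/2}, \tag{3.12}$$
$$(U_w\phi,s^{\mathcal N}\phi)=\tau_\ell\Gamma^s_\ell(w)+O(n^2\tau^{5/4}), \tag{3.13}$$
$$R^s_{\ell'}-R^s_\ell=-\varsigma_\ell\Gamma^s_\ell+\tfrac12\tau_\ell(\Gamma^s_\ell)^2+O(n^4\tau^{5/4}). \tag{3.14}$$

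*Proof.* Take $\Theta$ from Proposition 3.3 with $y=0$. By independence and monotonicity, $\mathbb E|\tilde u_\ell[\Theta](0)-\tilde v_\ell(0)|=\mathbb E|\Theta|\lesssim\tau^{1/2}$. Thus $\mathbb E|v_{\ell'}(0)-v_\ell(0)|\lesssim\tau^{1/2}$. Since $W$ is bounded and Lipschitz, (3.12) follows from (3.5).

Averaging over translations, the left-hand side of (3.13) equals
$$L^{-d}\big(V_{\ell'},s^{\mathcal N}\cos(wq)\,\mathcal C\,V_{\ell'}\big),\qquad\mathcal C=\delta^2\sum_{x,x'}(\varphi*\varphi)(x-x')\,q_xq_{x'}.$$
We have $|\mathcal C|\lesssim\tau\mathcal N^2$. By (3.12), replacing $V_{\ell'}$ with $V_\ell$ therefore costs $O(n^2\tau^{5/4})$. Counting shells gives $|\varphi*\varphi(z)-\varphi*\varphi(0)|\lesssim1$ for $|z|\le2D\ell$. So $|\mathcal C-\tau_\ell q^2|\lesssim\delta^2\mathcal N^2$ on basis vectors of diameter at most $2D\ell$. The others are handled by (3.6), and (3.13) follows.

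Next insert (3.7) in (3.10) for $\ell'$. At a cost $O(\kappa)$, the two arguments become $\tilde u_\ell[w+U_w\Theta](0)$ and $\tilde u^s_\ell[\Theta^s](0)$. The pair $(U_w\Theta,\Theta^s)$ is independent of the two local processes, and a common rotation preserves the joint law of the two noises. Hence
$$Q^s_{\ell'}(w)=\mathbb E\,Q^s_\ell(w+U_w\Theta-\Theta^s)+O(\kappa).$$
Replace $\Theta$ by $\phi$, at a cost $O(n\delta^2)$. The variable $U_w\phi-\phi^s$ has size $\tau^{1/2}$ and variance $2\varsigma_\ell-2(U_w\phi,s^{\mathcal N}\phi)$. Taylor's formula, (3.9) and (3.13) give
$$Q^s_{\ell'}-Q^s_\ell=(\varsigma_\ell-\tau_\ell\Gamma^s_\ell)(Q^s_\ell)''+O(n^4\tau^{5/4}).$$
Since $(Q^s_\ell)''=-\partial_s\Gamma^s_\ell$ and $R^0_\ell=0$, integrating in $s$ gives (3.14). ∎

The next estimate does not require knowing $\varsigma_\ell$.

**Lemma 3.5.** *Uniformly in $e^M\le\ell\le L$,*
$$\sum_kk^6\hat R^{s_*}_\ell(k)^2\lesssim1,\qquad\sum_{|k|\le K^2}k^6\hat R^1_\ell(k)^2\lesssim1. \tag{3.15}$$

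*Proof.* Take $s=s_*$, so that $n=K^6$. For a step, put $X=R^s_{\ell'}-R^s_\ell$, $a=\varsigma_\ell/\tau_\ell-\Gamma^s_\ell$ and $Z=a'=(R^s_\ell)'''$. By (3.14), $X$ equals $\frac12\tau_\ell a^2$ plus a constant, up to $O(n^4\tau^{5/4})$. Integrate by parts, moving all derivatives off the error term and using $\int Z^2Z'=0$. This gives
$$\int ZX'''=-\tau_\ell\int a\,(Z')^2+O(n^{10}\tau^{5/4}).$$
By (3.13) and the Cauchy–Schwarz inequality, $\tau_\ell a\ge-Cn^2\tau^{5/4}$. Hence $\int ZX'''\le Cn^{10}\tau^{5/4}$. Moreover $\|X\|_\infty\lesssim\tau$, so by interpolation
$$\int(X''')^2\le\|X\|_{L^2}^{3/2}\|\partial_w^{12}X\|_{L^2}^{1/2}\lesssim n^6\tau^{3/2}.$$
Thus $\int Z^2$ increases by at most $Cn^{10}\tau^{5/4}$ in one step.

Every $\ell$ is reached from $[e^M,e^{2M}]$ in $O(1/\tau)$ steps, and $n^{10}\tau^{1/4}\to0$. At the starting point, $\int Z^2\lesssim1$ by (3.11) and the same interpolation. This proves the first bound. The second follows from $\sum_k(\hat R^1_\ell-\hat R^{s_*}_\ell)(k)\lesssim K^{-6}$. ∎

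### 3.4 The vanishing part

**Proposition 3.6.** *Fix $t_0>0$. Uniformly over $\ell'\le L$ with $\delta^2\log\ell'\ge t_0$, and bumps $\psi$ at scales $r\in[e^{-M}\ell',\ell']$,*
$$\big\|\mathbf 1_{\mathcal N>K^3}\langle f_{\ell'},\psi\rangle\big\|^2=o(r^d).$$

The main task is to exclude large values of $q_\psi$. We split $q_\psi$ into the charges of much smaller balls. Large local charges cannot occur at many scales, because each such scale adds to the variance of an increment of $v_{\ell'}$. Small local charges are controlled by Lemma 3.5.

*Proof.* Drop the index $\ell'$ from $V,v,A$. Let $B$ be a ball of radius $r$ supporting $\psi$, and put
$$F=iq_\psi V,\qquad X_h=(U_{h\psi}-1)V,\qquad Y_h=(U_{h\psi}-1)v.$$
By Lemma 3.2(a), (3.1) and (3.2), for all $x$ and $h\in[\delta^2,1]$,
$$\mathbb E|Y_h(x)|\lesssim h,\qquad\mathbb EY_h(x)^2\preceq h. \tag{3.16}$$

*Step 1: reduction.* We shall prove that
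$$(X_h,|q_\psi|X_h)\preceq hr^dK^{-1/8}\qquad\text{for }\delta/K\le h\le1/K. \tag{3.17}$$
Let us first deduce the proposition.

The variable $\delta r^{-\alpha}(U_{h\psi}-1)F=r^{-\alpha}\langle Y_h,A\psi\rangle$ has size $\delta$ and first absolute moment $O(h)$. By (3.2), $\|(e^{ihq_\psi}-1)F\|^2\preceq r^dh/\delta$. Averaging over $h\in[\delta/K,2\delta/K]$ gives
$$\|\mathbf 1_{|q_\psi|\ge K/\delta}F\|^2\preceq r^d/K.$$
Where $1\le h|q_\psi|\le2$, we have $q_\psi^2\lesssim h^{-1}|q_\psi||e^{ihq_\psi}-1|^2$. Applying (3.17) for $O(|\log\delta|)$ dyadic values of $h$ then gives $\|\mathbf 1_{|q_\psi|>K}F\|^2=o(r^d)$.

What remains is at most $K^2\|\mathbf 1_{\mathcal N>K^3}\mathbf 1_{\mathcal N_B>0}V\|^2$. Average this over translates of $B$. The number of translates meeting a given support is $O(r^d\mathcal N)$, and it is $O(r^d)$ if $\operatorname{diam}\le r$. Using (3.12) twice, and (3.6) at the length $e^{-2M}\ell'$, we get $L^{-d}(V,\mathcal N\mathbf 1_{\operatorname{diam}>r}V)\lesssim\tau^{1/2}$. The remainder is thus $O(K^2r^d(K^{-3}+\tau^{1/2}))=o(r^d)$.

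*Step 2: large local charges.* Consider the dyadic $\rho$ with $K^{-1/2}\le\delta^2\log(r/\rho)\le2K^{-1/2}$. Let $\chi_y$ be the translates of a nonzero, nonnegative bump at scale $\rho$, centred at $y$. The function $\psi-\sum_y\psi(y)\chi_y/\|\chi_0\|_1$ is $O(\rho/r)$ and is supported in $2B$. Hence
$$|q_\psi|\lesssim\rho^{-d}\sum_{y\in B}\big(K^{-1}q_{\chi_y}^2+\mu_y\big)+\frac\rho r\mathcal N_{2B},\qquad\mu_y:=|q_{\chi_y}|\wedge K. \tag{3.18}$$
The last term contributes a negligible multiple of $r^d$ to (3.17).

We have $iq_{\chi_y}X_h=\delta^{-1}\langle Y_h,A\chi_y\rangle$. Split $Y_h$ into its parts inside and outside $3B$. The multipliers
$$\rho^{-d}|\widehat{A\chi_0}(p)|^2\lesssim\big((\rho/r)^d+(\rho|p|)^d\big)(1+\rho|p|)^{-20}$$
have a bounded sum over $\rho$, so Parseval's identity and (3.16) control the inner part. For the outer part, use Minkowski's inequality, (3.16), and the bound $\|\mathbf 1_{(3B)^c}A\chi_y\|_1\lesssim\rho^dr^{-\alpha}$ for $y\in B$. Together these give
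$$\sum_\rho\rho^{-d}\sum_{y\in B}\|q_{\chi_y}X_h\|^2\preceq\delta^{-2}h\Big(r^d+\sum_\rho\rho^d\Big)\lesssim\delta^{-2}hr^d.$$
There are of order $\delta^{-2}K^{-1/2}$ values of $\rho$. We can therefore fix one for which the terms $K^{-1}q_{\chi_y}^2$ in (3.18) contribute $\preceq hr^dK^{-1/2}$. It remains to show that, for each $y\in B$,
$$(X_h,\mu_yX_h)\preceq h\rho^dK^{-1/8}. \tag{3.19}$$

*Step 3: the local part of the energy.* Put $b=B(y,\rho)$ and $\ell=\rho/D^2$. For small $\delta$ we have $\ell\ge e^M$. Take $S$ and $\Theta$ from Proposition 3.3. For a function $X$ of $\xi_S$, let $X[\Theta]$ denote $U_\theta X$ evaluated at $\theta=\Theta$. Set $G=(1-\mathbb E_b)\mathbb E_{S^c}V_\ell$. We claim that
$$\|(1-\mathbb E_b)V-G[\Theta]\|^2\preceq\kappa^{3/2}\rho^d. \tag{3.20}$$

Let $E=V-(\mathbb E_{S^c}V_\ell)[\Theta]$. By (3.5), the left-hand side equals
$$\|(1-\mathbb E_b)E\|^2=\sum_{x\in b}\int_0^1(\nabla_xE,s^{\mathcal N_b}\nabla_xE)\,ds.$$
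Since $\Theta$ does not depend on $\xi_b$, Lemma 3.2(c) shows that $\nabla_xE=W(v(x))-W(\tilde u_\ell[\Theta](x))$ up to a negligible error. So $|\nabla_xE|\lesssim I_x[\Theta]$ by (3.7), again up to a negligible error. As $s^{\mathcal N_b}$ preserves positivity, this bound can be inserted in both factors.

All but a fraction $O(1/D)$ of the points $x\in b$ satisfy $B(x,D\ell)\subset b$. For these points, conditioning on $\xi_{S^c}$ gives
$$\int_0^1(I_x[\Theta],s^{\mathcal N_b}I_x[\Theta])\,ds=(I,(1+\mathcal N)^{-1}I),\qquad I:=I_0[0]=2\kappa+2i\sin(\kappa q)\tilde v_\ell(0).$$
We have $I\ge0$ and $\mathbb EI=2\kappa$, so $\|I\|^2\preceq\kappa$ by (3.2). The part with $\mathcal N>\kappa^{-1/2}$ is therefore $\preceq\kappa^{3/2}$. The other part is $O(\kappa^{3/2})$, because $|\sin\kappa q|\lesssim\kappa\mathcal N$. This proves (3.20).

*Step 4: small local charges.* We have $\mu_y=\mu_y(1-\mathbb E_b)$ and $\mu_y\le K$. Since $K\kappa^{3/2}\le hK^{-1/8}$, (3.20) allows us to replace $V$ by $G[\Theta]$ in (3.19). Put $\Theta'=U_{h\psi}\Theta$. After conditioning on $\xi_{S^c}$, we must bound
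$$\mathbb E\Big(G,\ \mu_y\big|e^{i(hq_\psi+(\Theta'-\Theta)q)}-1\big|^2G\Big),$$
where the inner product is taken in $\xi_S$.

On functions of $\xi_S$ we have $|q_\psi-\psi(y)q|\lesssim(D\rho/r)\mathcal N$. Since $(G,\mathcal NG)\lesssim(D\rho)^d$, replacing $q_\psi$ by $\psi(y)q$ costs a negligible multiple of $\rho^d$. The phase then becomes $\Xi q$, where $\Xi=h\psi(y)+\Theta'-\Theta$.

Up to $O(\delta^2)$ in $L^2$, the variable $\Theta'-\Theta$ equals $(U_{h\psi}-1)\phi_{\ell,\ell'}(y)$. The latter has size $K^{-1/4}$, and its first absolute moment is $O(h)$ by (3.16). Hence $\mathbb E|\Xi|\lesssim h$ and $\mathbb E\Xi^2\preceq hK^{-1/4}$, and so
$$\mathbb E|e^{ik\Xi}-1|^2\preceq h\,\vartheta(k),\qquad\vartheta(k):=\min(K^{-1/4}k^2,\ |k|,\ 1/h).$$

The variable $G$ is a projection of $V_\ell$ that is diagonal in our basis. By translation invariance,
$$(G,\mu_y\vartheta(q)G)\le L^{-d}\Big(V_\ell,\ \sum_{z\in\Lambda}\mu_z\,\vartheta(q)V_\ell\Big).$$
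We always have $\sum_z\mu_z\lesssim\rho^d\mathcal N$. If $\operatorname{diam}\le2D\ell=2\rho/D$, then only $O(\rho^d)$ terms are nonzero, and each $\chi_z$ varies by $O(1/D)$ on the support. In that case $\sum_z\mu_z\lesssim\rho^d(|q|\wedge K+\mathcal N/D)$. By (3.6), up to a negligible multiple of $\rho^d$,
$$(G,\mu_y\vartheta(q)G)\lesssim\rho^d\sum_k(|k|\wedge K)\,\vartheta(k)\,\hat R^1_\ell(k).$$
The last sum is at most
$$K^{-1/4}\sum_{|k|\le K^{1/4}}|k|^3\hat R^1_\ell(k)+\sum_{K^{1/4}<|k|\le K^2}k^2\hat R^1_\ell(k)+K^{-1}\sum_{|k|>K^2}k^2\hat R^1_\ell(k).$$
The first two terms are $O(K^{-1/8})$ by (3.15) and the Cauchy–Schwarz inequality. The third is $O(K^{-1})$ by (3.9). This proves (3.19). ∎

**Corollary 3.7.** *Fix $t_0>0$. Uniformly over steps with $\delta^2\log\ell\ge t_0$, one has $\varsigma_\ell=\tau\,(\Gamma^{s_*}_\ell(0)+o(1))$.*

*Proof.* Let $\mathcal S$ be the spectral density of the stationary field $\mathbf 1_{\mathcal N>K^3}f_{\ell'}$. By Lemma 3.1, $0\le\mathcal S\le\Gamma_0(0)$. A nonzero, nonnegative bump satisfies $|\hat\psi(p)|\gtrsim r^d$ for $|p|\le1/r$. Proposition 3.6 therefore gives
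$$L^{-d}\sum_{|p|\le1/r}\mathcal S(p)=o(r^{-d})\qquad\text{for }\ell\le r\le\ell'.$$
So each of the $O(M)$ shells inside $\{|p|\le1/\ell\}$ contributes $o(\delta^2)$ to $\|\mathbf 1_{\mathcal N>K^3}\phi\|^2$. The other shells contribute $O(\delta^2)$ in total. It follows that
$$0\le\varsigma_\ell-(\phi,s_*^{\mathcal N}\phi)\le o(\tau)+K^{-3}\varsigma_\ell,$$
and (3.13) concludes the proof. ∎

### 3.5 The new white noise

Take finitely many $\varphi_j\in C^\infty(\mathbf T^d)$ and $w_j\in\mathbf R$, and put $\psi_j=\varphi_j(\cdot/L)$. Then
$$F:=\sum_j\big(g(u_\varepsilon^{w_j})\cdot\xi_\varepsilon\big)(\varphi_j)=L^{-\alpha}\sum_jie^{iw_jq}q_{\psi_j}V_L .$$

**Lemma 3.8.** *Let $\ell=e^{-M}L$. Up to $o(1)$ in $L^2$, $F$ equals a centred variable whose cumulants of order at least $3$ tend to zero and whose variance is*
$$\sum_{j,j'}\Gamma^{s_*}_\ell(w_j-w_{j'})\int\varphi_j\varphi_{j'}+o(1).$$

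*Proof.* Each $\psi_j$ is a finite sum of bumps at scale $L$. By Proposition 3.6, (3.12) and (3.6), and since $K^3\tau^{1/4}\to0$, we may replace $V_L$ by
$$\hat V=\mathbf 1_{1\le\mathcal N\le K^3}\mathbf 1_{\operatorname{diam}\le2D\ell}V_\ell .$$
Sort the basis vectors by the lexicographically first point of their support, lifted to $\mathbf Z^d$. This gives an orthogonal, translation-covariant decomposition $\hat V=\sum_x\hat V_x$, in which $\hat V_x$ depends only on $\xi_{B(x,2D\ell)}$. On $\hat V_x$ we have $|q_{\psi_j}-\psi_j(x)q|\lesssim K^3De^{-M}$. Hence, up to $o(1)$ in $L^2$,
$$F=L^{-\alpha}\sum_xF_x,\qquad F_x=\sum_j\psi_j(x)\,iqe^{iw_jq}\hat V_x .$$

The $F_x$ are orthogonal. The variance thus has the stated form with $L^{-d}(\hat V,q^2\cos(wq)\hat V)$ in place of $\Gamma^{s_*}_\ell(w)$. The $k$-th Fourier coefficient of this function is at most $2k^2\hat R_\ell^{s_*}(k)$. For fixed $k$, it differs from $k^2\hat R_\ell^{s_*}(k)$ by $O(K^{-3})$. By (3.15), the two functions differ by $o(1)$ uniformly.

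Divide $\Lambda$ into $N\asymp(e^M/D)^d$ boxes with sides comparable to $D\ell$. The sum of $L^{-\alpha}F_x$ over a box has $L^2$ norm $O(N^{-1/2})$. By hypercontractivity [Jan97], its $L^p$ norm is at most $C_p^{K^3}N^{-1/2}$. These sums have a dependency graph of bounded degree, so the $p$-th cumulant of their total is at most $C_p^{K^3}N^{1-p/2}$. For $p\ge3$ this tends to zero, because $\log N\gtrsim M\gg K^3$. ∎

Adding a smooth linear functional of $\xi_\varepsilon$ to $F$ does not affect the cumulant estimate. The first chaos component of $U_wf_L(x)$ is $\mathbb E[g(w+v_L(0))]\cdot\xi_x$. Together with Theorem 1.2(ii), this gives the decomposition in Remark 1.4.

### 3.6 Concluding the proof

*Proof of Theorem 2.5.* Consider the times $T-i\tau\ge\tau$ with $i=0,1,\dots$. For $t\in[0,T]$, let $t'$ be the nearest of these times and put $\ell(t)=\exp(t'/(c_d\delta^2))$. Then $\ell(T)=L$, and consecutive values form steps.

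The functions $R^s_{\ell(t)}(w)$ are uniformly Lipschitz in $(s,w)$. By (3.14), for fixed $s<1$ they change by $O(\tau)$ in each step. Along a subsequence they therefore converge, uniformly in $(s,t,w)\in[0,1]\times[0,T]\times\mathbf R$, to a continuous function $R^s_t(w)$. For fixed $s<1$, (3.9) shows that all $w$-derivatives converge too. Put $\Gamma^s_t=-(R_t^s)''$.

By (3.15), the $\Gamma^s_t$ are bounded in $H^1$ uniformly in $s\le1$ and $t$, and so are the $\Gamma^{s_*}_{\ell(t)}$. Convergence of their Fourier coefficients thus gives
$$\Gamma^s\to\Gamma^1\ \text{ as }s\to1,\qquad\Gamma^{s_*}_{\ell(t)}\to\Gamma^1_t\ \text{ as }\varepsilon\to0, \tag{3.21}$$
both uniformly in $(t,w)$. By Corollary 3.7, $\varsigma_{\ell(t)}/\tau\to\sigma_t:=\Gamma^1_t(0)$ uniformly over the steps with $t\ge t_0$, for each $t_0>0$.

Now sum (3.14), starting from (3.11). The steps with $t\le t_0$ contribute $O(t_0)$. In the limit we obtain, for $s<1$,
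$$R^s_t=sR_*+\int_0^t\Big(-\sigma_r\Gamma^s_r+\tfrac12(\Gamma^s_r)^2\Big)dr .$$
Differentiating twice in $w$ gives (2.4). So $(\Gamma^s)$ is a graded flow.

Lemma 3.8 and (3.21) give the first convergence in Theorem 1.2(i) for finite-dimensional distributions. By Lemma 3.1, each Fourier coefficient of $g(u^w_\varepsilon)\cdot\xi_\varepsilon$ has second moment at most $\Gamma_0(0)$. This gives tightness in $H^{-a}$ for $a>d/2$. The second convergence follows from (1.3), since the Fourier multipliers of $(1+\mathcal L_\varepsilon)^{-1}$ are bounded by $1$ and converge pointwise.

For Theorem 1.2(ii), fix $\beta\in\mathbf R$ and consider a step. Given $\Theta$, the variable $\tilde u_\ell[\Theta](0)-\Theta$ has the law of $\tilde v_\ell(0)$. Proposition 3.3 therefore gives
$$\mathbb Ee^{i\beta v_{\ell'}(0)}=\mathbb Ee^{i\beta v_\ell(0)}\,\mathbb Ee^{i\beta\phi}+O(\kappa)=e^{-\beta^2\varsigma_\ell/2}\,\mathbb Ee^{i\beta v_\ell(0)}+O(\tau^{3/2}).$$
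There are $O(1/\tau)$ steps, the initial variable has variance $O(\tau)$, and $\sum\varsigma_\ell\to\int_0^T\sigma_t\,dt=\Sigma_T$. Hence $\mathbb Ee^{i\beta v_L(0)}\to e^{-\beta^2\Sigma_T/2}$. Since $u^w_\varepsilon(0)$ has the law of $w+v_L(0)$, this proves (ii). ∎

## References

[ACK83] D. G. Aronson, L. A. Caffarelli, S. Kamin. How an initially stationary interface begins to move in porous medium flow. *SIAM J. Math. Anal.* 14 (1983).

[CGL99] R. Chitra, T. Giamarchi, P. Le Doussal. Disordered periodic systems at the upper critical dimension. *Phys. Rev. B* 59 (1999).

[CGT24] G. Cannizzaro, M. Gubinelli, F. Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. *Comm. Math. Phys.* 405 (2024).

[CH16] A. Chandra, M. Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

[Cha14] S. Chatterjee. *Superconcentration and Related Topics*. Springer, 2014.

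[CSZ17] F. Caravenna, R. Sun, N. Zygouras. Universality in marginally relevant disordered systems. *Ann. Appl. Probab.* 27 (2017).

[DaG26] K. Dareiotis, M. Gerencsér. Itô perspective on variance renormalisation. arXiv:2603.22272.

[DEHP24] B. Dembin, D. Elboim, D. Hadas, R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.

[DG22] A. Dunlap, Y. Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. *Ann. Probab.* 50 (2022).

[DGr23] A. Dunlap, C. Graham. Renormalization flow for the 2D nonlinear stochastic heat equation: pointwise statistics and universality. arXiv:2308.11850.

[DS26] Y. Deng, H. Shen. The four-dimensional Anderson model: a case study for critical SPDEs. arXiv:2607.10105.

[Fis86] D. S. Fisher. Interface fluctuations in disordered systems: $5-\epsilon$ expansion and failure of dimensional reduction. *Phys. Rev. Lett.* 56 (1986).

[GH26] M. Gerencsér, Y.-S. Hsu. Variance renormalisation in regularity structures – the case of $2d$ gPAM. arXiv:2602.17369.

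[GL95] T. Giamarchi, P. Le Doussal. Elastic theory of flux lattices in the presence of weak disorder. *Phys. Rev. B* 52 (1995).

[GR26] S. Gabriel, T. Rosati. Fluctuations in the weakly coupled 4D Anderson Hamiltonian. arXiv:2602.22509.

[GT24] M. Gerencsér, F. Toninelli. Weak coupling limit of KPZ with rougher than white noise. arXiv preprint, 2024.

[Hai14] M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014).

[Hai25] M. Hairer. Renormalisation in the presence of variance blowup. arXiv:2401.10868.

[Jan97] S. Janson. *Gaussian Hilbert Spaces*. Cambridge University Press, 1997.

[LD06a] P. Le Doussal. Finite temperature functional RG, droplets and decaying Burgers turbulence. *Europhys. Lett.* 76 (2006).

[LD06b] P. Le Doussal. Chaos and residual correlations in pinned disordered systems. arXiv:cond-mat/0505679.

[LSU68] O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva. *Linear and Quasi-linear Equations of Parabolic Type*. AMS, 1968.

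[SVBO88] U. Schulz, J. Villain, E. Brézin, H. Orland. Thermal fluctuations in some random field models. *J. Stat. Phys.* 51 (1988).
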